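\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newenvironment{proof}{\noindent{\bf proof:}\par}{\hfill$\square$\medskip}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\vir}{{\rm vir}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\Pic}{{\rm Pic}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

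\begin{center}
{\large\bf Modularity of Gromov--Witten invariants for elliptic Calabi--Yau 3-folds by blowing up the base, a proof of the holomorphic anomaly conjecture}

\vspace{20pt}
{\bf Abstract}
\end{center}

The holomorphic anomaly conjecture for elliptic Calabi--Yau 3-folds (2012) predicts that, in each genus and over each curve class of the base, the Gromov--Witten invariants are the Fourier coefficients of a quasi-modular form, whose dependence on $E_2$ obeys a recursion. For all genera and classes, it was known only for fibrations whose elliptic curve is constant or varies in a single direction of the base.

We prove it for every smooth Weierstrass Calabi--Yau 3-fold over a weak del Pezzo surface, including the degree 18 hypersurface fibred over $\PP^2$. We show that blowing up a point of the base acts on the partition function by a linear transformation with universal weights. At most nine blow-ups lead to the Schoen manifold, where the conjecture is a theorem of Oberdieck and Pixton. The weights are then shown to be modular in two steps: their transformation law is read on a K3 fibration, and their poles are excluded with a pencil of rational elliptic surfaces.

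\section{Introduction}

Gromov--Witten theory attaches to a Calabi--Yau 3-fold $X$ a sequence of formal series $F_0,F_1,F_2,\dots$, the amplitudes of the A-model topological string. Mirror symmetry predicts that these series are analytic functions which are almost invariant under a monodromy group, and that the failure of invariance is governed by holomorphic anomaly equations \cite{BCOV}. This structure reduces the computation of infinitely many invariants to that of finitely many.

\medskip
{\bf Toric 3-folds.}
When $X$ is toric, the $F_g$'s are computed by the topological recursion on the mirror curve. This is the BKMP conjecture \cite{BKMP}, proved by Eynard and Orantin \cite{EO} and extended to orbifolds in \cite{FLZ}. The anomaly equations are then properties of the recursion \cite{EMO}. The proof starts from torus localization on $X$, which is not available for a compact Calabi--Yau 3-fold.

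\medskip
{\bf Methods for compact 3-folds.}
Two approaches have been successful:

- one may place $X$ inside an {\bf auxiliary space} with a torus action. This gave the anomaly equations for the quintic \cite{CGL,GJR}, and recently its conifold gap \cite{CGYZ}. It relies on an explicit presentation of $X$ as a hypersurface.

- one may {\bf degenerate} $X$ into simpler pieces \cite{LR,Li,MP}. This is very general, but it gives a modular structure only if one is already known on each piece.

\medskip
{\bf The elliptic case.}
When $X$ is an elliptic fibration over a surface $B$, the monodromy group contains $SL_2(\ZZ)$ and the prediction becomes very concrete. Let $F_{g,\beta}(q)$ count the curves of genus $g$ lying over a class $\beta\neq0$ of $B$, with $q$ recording the degree along the fibre. Following \cite{HST}, it was conjectured by Klemm, Manschot and Wotschke \cite{KMW} and by Alim and Scheidegger \cite{AS} that $F_{g,\beta}$ is a quasi-modular form of weight $2g-2$, and that
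$$
-24\,\frac{\partial F_{g,\beta}}{\partial E_2}
=\beta\cdot(\beta+K_B)\,F_{g-1,\beta}
+\sum_{\substack{g_1+g_2=g\\ \beta_1+\beta_2=\beta}}\beta_1\cdot\beta_2\,F_{g_1,\beta_1}F_{g_2,\beta_2}.
$$
We state this precisely as conjecture \ref{conj}. Huang, Katz and Klemm \cite{HKK} observed that it is the modular transformation law of a Jacobi form in the string coupling, and made it the basis of their all-genus computations on compact 3-folds.

Oberdieck and Pixton extended the conjecture to all elliptic fibrations, and proved it for products \cite{OP1} and for the Schoen manifold \cite{OP2}. The Enriques Calabi--Yau is treated in \cite{O}. In these cases the elliptic curve is constant, or is pulled back from a curve. Over a base such as $\PP^2$ it varies in both directions, and the discriminant is a curve with cusps. There, to our knowledge, one had only results in low genus (see \cite{KMW,Greer}) and results for special classes, such as those in the fibres of a K3 fibration \cite{PT}.

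\medskip
The goal of this article is to prove the conjecture {\bf in all genera and all classes, for every smooth Weierstrass Calabi--Yau 3-fold over a weak del Pezzo surface} (theorem \ref{thmain}). The conjecture of \cite{HKK} has a second half, the elliptic transformation law in the string coupling. It is known for reduced classes \cite{OS}, and we do not prove it here.

\medskip
{\bf Sketch of the proof:}

- if $B'$ is the blow-up of $B$ at a point, the 3-fold over $B$ degenerates to the union of the 3-fold over $B'$ and of a piece which does not depend on $B$ (lemma \ref{lemdeg}). This is the transition known in F-theory from \cite{MV}.

- for dimension reasons, in each degree only one boundary condition survives in the degeneration formula. We deduce a {\bf blow-down formula} $Z_\beta(B)=\sum_j c_j\,Z_{\beta-je}(B')$ for the partition functions, where $e$ is the exceptional curve and the weights $c_j$ are universal (theorem \ref{thblow}).

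- iterating, every 3-fold under consideration is expressed through the Schoen manifold and the $c_j$'s. We do not compute the $c_j$'s from their definition. We use their universality, and study them on two test geometries.

- the first test is the {\bf K3 fibration} over $\PP^1\times\PP^1$, where both sides of the formula are known. It gives the transformation law of $c_j$ (proposition \ref{propindex}), but it involves a division which could create poles. The idea that heterotic strings should be recovered from pairs of E-strings in this geometry is due to \cite{HLV}.

- the second test is a {\bf pencil of rational elliptic surfaces}, which is not Calabi--Yau. There the division is by a unit, and this excludes the poles (proposition \ref{propconv}).

\medskip
The article is organised as follows:
\begin{itemize}
\item Section 2 recalls the geometry of Weierstrass fibrations and constructs the degeneration.
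\item Section 3 defines the A-model amplitudes and proves the blow-down formula.
\item Section 4 states the conjecture, studies the weights, and finishes the proof.
\item Section 5 is a conclusion.
\item Appendix A collects results of \cite{OP1,OP2}, and appendix B contains the proof of a technical lemma.
\end{itemize}

\section{Reminder: geometry of elliptic Calabi--Yau 3-folds}

\subsection{Weierstrass fibrations}

Let $B$ be a smooth projective rational surface, and $L$ a line bundle on $B$ such that $6L$ is base point free. Given $a\in H^0(B,4L)$ and $b\in H^0(B,6L)$, the equation
\begin{equation}
y^2z=x^3+a\,xz^2+b\,z^3
\end{equation}
defines a hypersurface in a $\PP^2$-bundle over $B$. We write $\pi$ for its projection to $B$, and $\sigma$ for the section $x=z=0$. The hypersurface is always smooth along $\sigma$, and by Bertini's theorem it is smooth everywhere for general $b$. The pairs $(a,b)$ for which it is smooth form a connected open set.

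\begin{definition}
We denote by $X(B,L)$ any smooth member of this family, and we set
\begin{equation}
W=\sigma+\tfrac12\,\pi^*L.
\end{equation}
For a curve class $\delta$ of $X(B,L)$, we call $\pi_*\delta$ its base class and $W\cdot\delta$ its degree.
\end{definition}

The canonical class of $X(B,L)$ is $\pi^*(K_B+L)$, so the Calabi--Yau case is $L=-K_B$. The normal bundle of $\sigma$ is $-L$, and thus $\sigma+\pi^*L$ is nef. For an effective class $\delta$ with base class $\beta$, this gives
\begin{equation}\label{eqdegree}
W\cdot\delta\ \in\ -\tfrac12\,L\cdot\beta+\ZZ_{\geq0}.
\end{equation}
Since $\sigma$ is relatively ample, only finitely many effective classes have a given base class and a given degree.

A weak del Pezzo surface is a surface with $-K_B$ nef and big. Then $-6K_B$ is base point free. Two examples are:

$\bullet$ $B=\PP^2$. Then $X(B,-K_B)$ is the resolved hypersurface of degree 18 in $\PP(1,1,1,6,9)$.

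$\bullet$ $B=\FF_0=\PP^1\times\PP^1$. Then $X(B,-K_B)$ is the STU model. Each ruling of $B$ makes it a K3 fibration.

\medskip
The same equation over $(\PP^1,\cO(1))$ defines a rational elliptic surface, which we call $R$. We shall also need the 3-fold
\begin{equation}
V=X(\PP^2,\cO(1)),
\end{equation}
which contains $R$ as the preimage of a general line. The pairs $(V,R)$ form a connected family.

\subsection{Blowing up the base}

\begin{definition}
Let $B'$ be the blow-up of $B$ at a point $p$, with exceptional curve $e$, and let $L'=L-e$. The blow-up is called admissible if both $6L$ and $6L'$ are base point free.
\end{definition}

We use the same letter for a class on $B$ and for its pull-back to $B'$. Notice that
\begin{equation}\label{eqcrepant}
K_{B'}+L'=K_B+L .
\end{equation}
Since $L'\cdot e=1$, for general coefficients the preimage of $e$ in $X(B',L')$ is a copy of $R$.

\begin{lemma}\label{lemdeg}
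For an admissible blow-up, there is a projective family with smooth total space, over a neighbourhood of $0$ in $\CC$, whose general fibre is $X(B,L)$ and whose central fibre is the transverse union
$$X(B',L')\cup_R V .$$
The classes pulled back from $B$ extend to the total space. So does $W$, and its extension restricts to $W$ on both components.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the blow-up of $B\times\CC$ at $(p,0)$, with exceptional divisor $D\simeq\PP^2$, and let $t$ be the coordinate on $\CC$. The central fibre is $B'\cup_eD$. The line bundle $\mathcal L=L-D$ restricts to $L'$ on $B'$, and to $\cO(1)$ on $D$.

Consider the sections $b=b_0+t^6b_1$ of $6\mathcal L$, where $b_0\in H^0(B,6L)$ vanishes to order $6$ at $p$, and $b_1\in H^0(B,6L)$ is arbitrary. The $b_0$'s generate $6\mathcal L$ along $B'$, because $6L'$ is base point free. If $b_1(p)\neq0$, then $t^6b_1$ generates it along $D\setminus e$. So for $a=0$ and general $b$, the Weierstrass fibration over $(\mathcal B,\mathcal L)$ has smooth restrictions to $B'$, to $D$ and to $e$.

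The first two restrictions are smooth Cartier divisors with a smooth intersection. Hence the total space is smooth along them, they meet transversally, and the nearby fibres are smooth. The extension of $W$ is $\sigma+\frac12\pi^*\mathcal L$.
\end{proof}

\subsection{The Schoen manifold}\label{secschoen}

Let $S$ be the blow-up of $\PP^2$ at the nine base points of a general pencil of cubics. Then $-K_S$ is the pull-back of $\cO(1)$ by the elliptic fibration $S\to\PP^1$. The coefficients $a,b$ are thus pulled back from $\PP^1$, and
\begin{equation}
X(S,-K_S)=S\times_{\PP^1}R .
\end{equation}
This is the Schoen manifold.

The surface $S$ has no $(-2)$-curve. A general del Pezzo surface $B$ of degree $d=K_B^2$ is obtained from such an $S$ by $d$ contractions, and all the intermediate surfaces are del Pezzo. We thus have a chain of admissible blow-ups
\begin{equation}\label{eqchain}
B=B_0\leftarrow B_1\leftarrow\dots\leftarrow B_d=S,\qquad L_i=-K_{B_i}.
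\end{equation}

\section{A-model side}

\subsection{Gromov--Witten invariants}

All our series belong to the field $\KK=\QQ((q^{1/2}))((u))$, where $u$ is the string coupling. One of our test geometries is not Calabi--Yau, so we allow one kind of insertion. We fix a curve $C\subset B$, which plays no role when $L=-K_B$.

\begin{definition}\label{defF}
Let $X=X(B,L)$ and $0\neq\beta\in H_2(B,\ZZ)$. With $r=-(K_B+L)\cdot\beta$, we define
\begin{equation}
F_{g,\beta}=\frac1{r!}\sum_{\pi_*\delta=\beta}q^{W\cdot\delta}\int_{[\Mbar_{g,r}(X,\delta)]^\vir}\ \prod_{i=1}^r\ev_i^*[\sigma(C)] ,
\end{equation}
and $F_{g,\beta}=0$ if $r<0$. The partition functions $Z_\beta=Z_\beta(B,L)\in\KK$ are defined by
\begin{equation}\label{eqZ}
1+\sum_{\beta\neq0}Z_\beta\,Q^\beta=\exp\Big(\sum_{\beta\neq0}\sum_{g\geq0}u^{2g-2}F_{g,\beta}\,Q^\beta\Big).
\end{equation}
In the Calabi--Yau case we write $Z_\beta(B)$.
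\end{definition}

Thus $Z_\beta$ counts possibly disconnected curves, all of whose connected components have a non-zero base class. It vanishes if $\beta$ is not effective. By deformation invariance, it does not depend on $(a,b)$.

\subsection{The blow-down formula}

\begin{theorem}[Blow-down formula]\label{thblow}
There exist $c_0=1,c_1,c_2,\dots\in\KK$ with the following property. For every admissible blow-up at a point $p\notin C$, and every non-zero $\beta\in H_2(B,\ZZ)$,
\begin{equation}\label{eqblow}
Z_\beta(B,L)=\sum_{j\geq0}c_j\ Z_{\beta-je}(B',L').
\end{equation}
The sum is finite, and the $c_j$'s do not depend on $B$, $L$, $C$ or $\beta$.
\end{theorem}

\begin{proof}
Let $X'=X(B',L')$. We compare two degenerations which both contain the pair $(X',R)$, in the manner of \cite{LR,MP}. In both, the cycle $\sigma(C)$ specializes to a cycle of $X'$ disjoint from $R$, so all the insertions are on the side of $X'$.

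We use the degeneration formula of \cite{Li}, summed over the classes with a given base class and degree. A connected component with zero base class does not meet the relative divisor, so it is never glued to anything. The formula therefore remains valid when such components are omitted everywhere, as in definition \ref{defF}.

\smallskip
$\bullet$ {\bf Boundary conditions.} Consider relative maps to $(X',R)$ with base class $\beta-ie$. Their contact orders with $R$ form a partition $\mu$ of $(\beta-ie)\cdot e=i$, with $s\leq i$ parts. By \eqref{eqcrepant}, the integer $r$ is the same for $\beta-ie$ as for $\beta$. With $r$ interior marked points, the virtual dimension is
$$2r+s-i .$$
The interior insertions have codimension $2r$. So the invariant vanishes unless $s=i$ and every contact point carries the class $1\in H^0(R)$. On the other side of $R$ one then has $i$ simple contact points, each carrying the class of a point.

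Let $Z^{\rm rel}_i\in\KK$ be the generating series of these invariants of $(X',R)$, multiplied by the gluing factor $u^{2i}/i!$. It vanishes for large $i$, because $\beta-ie$ is then not effective.

\smallskip
$\bullet$ {\bf First degeneration.} Lemma \ref{lemdeg} gives
\begin{equation}\label{eqdeg1}
Z_\beta(B,L)=\sum_{i\geq0}v_i\,Z_i^{\rm rel}.
\end{equation}
Here $v_i\in\KK$ is the series of $(V,R)$ with base class $i$ times a line, and with $i$ simple contacts through given points of $R$. It is universal, and $v_0=1$.

\smallskip
$\bullet$ {\bf Second degeneration.} We degenerate $X'$ to the normal cone of $R$. The new component is $P=\PP_R(\pi^*\cO(-1)\oplus\cO)$, which is a Weierstrass fibration over $\FF_1$. The negative section of $\FF_1$ is identified with $e$, and $P$ is glued along the preimage of a positive section. Let $f$ be the class of the ruling of $\FF_1$.

For $j\geq0$, the class $\beta-je$ splits into $\beta-ie$ on $X'$ and $if+(i-j)e$ on $P$. The latter is effective only if $i\geq j$. Hence
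\begin{equation}\label{eqdeg2}
Z_{\beta-je}(B',L')=\sum_{i\geq j}w_{j,i}\,Z_i^{\rm rel},
\end{equation}
where $w_{j,i}\in\KK$ is the series of $(P,R)$ with base class $if+(i-j)e$, and with $i$ simple contacts through given points. It is also universal, and $w_{0,0}=1$.

The coefficient of $u^{-2i}q^0$ in $w_{i,i}$ counts the $i$ fibres of $P\to R$ through the given points, and equals $1$. So $w_{i,i}\neq0$, and we may define the $c_j$'s recursively in the field $\KK$ by
\begin{equation}
\sum_{j=0}^ic_j\,w_{j,i}=v_i .
\end{equation}
Multiplying \eqref{eqdeg2} by $c_j$ and summing over $j$ gives the right hand side of \eqref{eqdeg1}.
\end{proof}

\section{Modular side}

\subsection{Quasi-modular forms and the conjecture}

Let $q=e^{2\pi i\tau}$. Let $E_2,E_4,E_6$ be the Eisenstein series with constant term $1$, and let $\eta^{12}=q^{1/2}\prod_{n\geq1}(1-q^n)^{12}$, which has weight $6$. Quasi-modular forms are the elements of the graded polynomial ring $\QQ[E_2,E_4,E_6]$. The derivative $\partial/\partial E_2$ is taken at fixed $E_4$, $E_6$ and $\eta^{12}$.

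\begin{conjecture}[\cite{KMW,AS}, see also \cite{HKK,OP2}]\label{conj}
Let $X=X(B,-K_B)$. For every $g\geq0$ and $\beta\neq0$, with $k=-K_B\cdot\beta$, the series $\eta^{12k}F_{g,\beta}$ is a quasi-modular form of weight $2g-2+6k$. Moreover
\begin{equation}\label{eqHAE}
-24\,\frac{\partial F_{g,\beta}}{\partial E_2}
=\beta\cdot(\beta+K_B)\,F_{g-1,\beta}
+\sum_{\substack{g_1+g_2=g\\ \beta_1+\beta_2=\beta}}\beta_1\cdot\beta_2\ F_{g_1,\beta_1}F_{g_2,\beta_2},
\end{equation}
where $F_{-1,\beta}=0$ and the sum is over ordered pairs of non-zero classes.
\end{conjecture}

We split this statement into a transformation law and a regularity property.

\begin{definition}
Let $A\in\KK$.

$\bullet$ $A$ has index $h\in\ZZ$ if
$$e^{h\,u^2E_2/12}\,A=\sum_jm_j\,u^j ,$$
where each $m_j$ is a quotient of two homogeneous elements of $\QQ[E_4,E_6,\eta^{12}]$, of total weight $j$.

$\bullet$ $A$ is convergent if the coefficient of each power of $u$ converges for $0<|q|<1$.
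\end{definition}

The series of index $h$ form a $\QQ$-vector space. Indices add under multiplication, and subtract under division. The convergent series form a ring, in which a series is invertible if its leading coefficient in $u$ is a non-zero constant.

For $\beta\in H_2(B,\ZZ)$ we set $h(\beta)=\frac12\,\beta\cdot(\beta+K_B)$. Since $K_{B'}=K_B+e$, we have
\begin{equation}\label{eqh}
h(\beta-je)=h(\beta)-\frac{j(j-1)}2 .
\end{equation}

\begin{lemma}\label{lemequiv}
Conjecture \ref{conj} holds for $B$ if and only if, for all $\beta\neq0$, the series $Z_\beta(B)$ is convergent and has index $h(\beta)$.
\end{lemma}

\begin{proof}
The weight and the integer $k$ are additive. So by \eqref{eqZ}, the first part of the conjecture says that the coefficient of $u^j$ in $\eta^{12k}Z_\beta$ is quasi-modular of weight $j+6k$. Differentiating \eqref{eqZ} shows that \eqref{eqHAE} is equivalent to
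$$\frac{\partial Z_\beta}{\partial E_2}=-\frac{h(\beta)}{12}\,u^2\,Z_\beta .$$
The conjecture thus says that $e^{h(\beta)u^2E_2/12}Z_\beta=\sum_jm_ju^j$, where $\eta^{12k}m_j\in\QQ[E_4,E_6]$ has weight $j+6k$. This implies convergence and the index property.

Conversely, assume these two properties. By \eqref{eqdegree}, $\eta^{12k}m_j$ belongs to $\QQ[[q]]$. By the index property it can be written $m+\eta^{12}m'$, with $m,m'$ meromorphic modular forms for $SL_2(\ZZ)$. Since its exponents are integers, $m'=0$. By convergence, $m$ has no pole in the upper half plane. So it is a holomorphic modular form of weight $j+6k$.
\end{proof}

\subsection{Two known cases}

The first case is the Schoen manifold. The following is the result of \cite[Introduction]{OP2} on its quasi-Jacobi property and anomaly equation. We set to zero the elliptic variables attached to the $E_8$ lattice of $R$, and extract the coefficient of one class of $S$.

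\begin{theorem}[Oberdieck--Pixton \cite{OP2}]\label{thschoen}
Conjecture \ref{conj} holds for $B=S$. In other words, every $Z_\beta(S)$ is convergent and has index $h(\beta)$.
\end{theorem}

The second case concerns the classes $\ell f$ of $\FF_0$, where $f$ is a ruling. The curves over them lie in the fibres of a K3 fibration. With
$$\Theta=2\sin\frac u2\ \prod_{n\geq1}\frac{(1-e^{iu}q^n)(1-e^{-iu}q^n)}{(1-q^n)^2},$$
we define
\begin{equation}
\varphi(\tau,u)=\frac{-2\,E_4E_6}{\eta^{24}\,\Theta^2}=\sum_{n\geq-1}\varphi_n(u)\,q^n ,
\end{equation}
and $\varphi_n=0$ for $n<-1$. This is a meromorphic Jacobi form of weight $0$ and index $-1$, in the variable $u/2\pi$.

The next theorem combines the Gromov--Witten/Noether--Lefschetz correspondence \cite{MPNL}, the Noether--Lefschetz numbers of the STU model \cite{KMPS}, and the Katz--Klemm--Vafa formula proved in \cite{PT}.

\begin{theorem}[\cite{MPNL,KMPS,PT}]\label{thSTU}
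The Gopakumar--Vafa invariants $n_g$ of $X(\FF_0,-K_{\FF_0})$, in the class with base class $\ell f$ ($\ell\geq1$) and degree $m$, are given by
$$\sum_gn_g\,\Big(2\sin\frac u2\Big)^{2g-2}=\varphi_{\ell m}(u).$$
\end{theorem}

\begin{corollary}\label{corSTU}
$Z_{\ell f}(\FF_0)$ has index $h(\ell f)=-\ell$.
\end{corollary}

\begin{proof}
By the definition of Gopakumar--Vafa invariants,
$$\sum_gu^{2g-2}F_{g,\ell f}=\sum_{ad=\ell}\frac1a\sum_m\varphi_{dm}(au)\,q^{am}
=\frac1\ell\sum_{ad=\ell}\ \sum_{b=0}^{d-1}\varphi\Big(\frac{a\tau+b}d,\,au\Big).$$
This is the image of $\varphi$ by the Hecke operator $V_\ell$ of \cite[\S4]{EZ}, so it is a meromorphic Jacobi form of weight $0$ and index $-\ell$. Multiplying it by $e^{-\ell u^2E_2/12}$ removes the exponential factor from its modular transformation law. The Laurent coefficients in $u$ then become modular forms, meromorphic at the cusp. So the series has index $-\ell$ in our sense. Since $-\ell$ is linear in $\ell$, the property survives the exponential \eqref{eqZ}.
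\end{proof}

\subsection{Weights of exceptional curves: the index}

\begin{proposition}\label{propindex}
The weight $c_\ell$ has index $\ell(\ell-1)/2$.
\end{proposition}

\begin{proof}
We apply theorem \ref{thblow} along the chain \eqref{eqchain} for $B=\FF_0$. It consists of eight blow-ups, with exceptional curves $e_1,\dots,e_8$. The eight points lie on distinct fibres of the ruling $f$, since $S$ has no $(-2)$-curve.

An effective class with zero intersection with $f$ is a sum of classes $f$, $e_a$ and $f-e_a$. So for $j_a\geq0$, the class $\ell f-\sum j_ae_a$ is effective only if $\sum j_a\leq\ell$. We obtain
\begin{equation}\label{eqtest1}
Z_{\ell f}(\FF_0)=\sum_{j_1+\dots+j_8\leq\ell}c_{j_1}\cdots c_{j_8}\ Z_{\ell f-\sum_aj_ae_a}(S).
\end{equation}

We argue by induction on $\ell$, starting from $c_0=1$. The left hand side has index $-\ell$ by corollary \ref{corSTU}. By theorem \ref{thschoen}, equation \eqref{eqh} and the induction hypothesis, so has every term in which all $j_a<\ell$. The remaining terms add up to
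$$c_\ell\,N_\ell,\qquad N_\ell=\sum_{a=1}^8Z_{\ell(f-e_a)}(S),$$
and $N_\ell$ has index $-\ell-\ell(\ell-1)/2$.

It remains to see that $N_\ell\neq0$. The only curve with base class $f-e_a$ and degree $-1/2$ is the image by $\sigma$ of the $(-1)$-curve of that class. Its normal bundle is $\cO(-1)\oplus\cO(-1)$, so $F_{0,f-e_a}=q^{-1/2}(1+O(q))$. Hence the coefficient of $u^{-2\ell}q^{-\ell/2}$ in $N_\ell$ is $8/\ell!$. We may thus divide by $N_\ell$.
\end{proof}

This argument does not show that $c_\ell$ is convergent. Indeed $F_{0,f-e_a}$ equals $E_4/\eta^{12}$, so the division by $N_\ell$ could create poles at the zeroes of $E_4$.

\subsection{Weights of exceptional curves: absence of poles}\label{secpoles}

We now choose a test geometry in which the division is harmless. Let $B=\FF_1$ be the blow-up of $\PP^2$ at a point $p_0$, with exceptional curve $e_0$. Let $H$ be the class of a line, and $f=H-e_0$ the ruling. We take
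$$L=H,\qquad C=e_0,\qquad Y=X(\FF_1,H).$$
The ruling makes $Y$ a family of rational elliptic surfaces over $\PP^1$. Since $L$ is trivial on $e_0$, all of them contain the same elliptic curve $E$, and the preimage of $e_0$ is $E\times e_0$.

We blow up a point $p\notin e_0$. Then $L'=H-e$ defines the pencil of lines through $p$, so the blow-up is admissible. Let $Y'=X(B',L')$. Let $e'=f-e$ be the proper transform of the line through $p_0$ and $p$. We have $L'\cdot e'=0$, and the preimage of $e'$ is $E\times e'$.

\begin{lemma}\label{lemtest}
For all $\ell\geq1$ and $0\leq j\leq\ell$, the series $Z_{\ell f}(B,L)$ and $Z_{\ell f-je}(B',L')$ are convergent.
\end{lemma}

The proof is given in appendix \ref{appproof}. It expresses both series through invariants of the surface $R$ and of the curve $E$. For $Y'$ this is done by torus localization, and for $Y$ by Abel's theorem on $E$.

\begin{proposition}\label{propconv}
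The weight $c_\ell$ is convergent.
\end{proposition}

\begin{proof}
Theorem \ref{thblow} reads
\begin{equation}\label{eqtest2}
Z_{\ell f}(B,L)=c_\ell\,Z_{\ell e'}(B',L')+\sum_{j<\ell}c_j\,Z_{\ell f-je}(B',L').
\end{equation}

A connected curve with base class $e'$ lies in $E\times e'$. In genus zero it must be one of the curves $\{x\}\times e'$. These have degree $0$ and normal bundle $\cO\oplus\cO(-1)$, so they are unobstructed. They sweep out the divisor $E\times e'$, which meets $\sigma(e_0)$ transversally in one point. Since $r=1$ for the class $e'$, we find $F_{0,e'}=1$, with no correction in $q$. Therefore
$$Z_{\ell e'}(B',L')=\frac{u^{-2\ell}}{\ell!}\,\big(1+O(u^2)\big).$$
By lemma \ref{lemtest}, this is an invertible element of the ring of convergent series. The proposition follows from \eqref{eqtest2} and lemma \ref{lemtest}, by induction on $\ell$.
\end{proof}

\subsection{Finishing the proof}

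\begin{theorem}\label{thmain}
Conjecture \ref{conj} holds for every smooth Weierstrass Calabi--Yau 3-fold over a weak del Pezzo surface $B$. In other words, for all $g\geq0$ and all $\beta\neq0$, the series $\eta^{12k}F_{g,\beta}$ is a quasi-modular form of weight $2g-2+6k$, where $k=-K_B\cdot\beta$, and the anomaly equation \eqref{eqHAE} holds.
\end{theorem}

\begin{proof}
A weak del Pezzo surface deforms to a general del Pezzo surface. Since $H^1(B,-mK_B)=0$ for $m\geq0$, the coefficients $a,b$ deform with it. By deformation invariance, we may thus assume that $B$ is the first term of a chain \eqref{eqchain}. Applying theorem \ref{thblow} at each step gives the finite sum
\begin{equation}\label{eqfinal}
Z_\beta(B)=\sum_{j_1,\dots,j_d\geq0}c_{j_1}\cdots c_{j_d}\ Z_{\beta-\sum_aj_ae_a}(S).
\end{equation}
Every term is convergent, by proposition \ref{propconv} and theorem \ref{thschoen}. By proposition \ref{propindex}, theorem \ref{thschoen} and \eqref{eqh}, every term has index
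$$\sum_a\frac{j_a(j_a-1)}2+h\Big(\beta-\sum_aj_ae_a\Big)=h(\beta).$$
We conclude with lemma \ref{lemequiv}.
\end{proof}

\begin{corollary}
The series $F_{g,\beta}$ is determined by the right hand side of \eqref{eqHAE}, together with the invariants of degree $n-k/2$ for $0\leq n\leq(g-1+3k)/6$.
\end{corollary}

\begin{proof}
Two solutions differ by $\eta^{-12k}$ times a modular form of weight $w=2g-2+6k$. Such a form is zero if it vanishes at $q=0$ to an order larger than $w/12$.
\end{proof}

\begin{remark}\rm
Here is a numerical check, which is not used in the proof. The term of lowest order in $q$ of \eqref{eqtest1} for $\ell=1$ gives $c_1=-q^{-1/2}(2\sin\frac u2)^{-2}(1+O(q))$. Since $c_1$ is convergent and has index $0$, we get
$$c_1=-\eta^{-12}\Big(E_4\,u^{-2}+\frac{E_6}{12}+O(u^2)\Big).$$
For the class $H$ of a line in $\PP^2$, the genus zero part of \eqref{eqblow} then reads
$$F_{0,H}(\PP^2)=F_{0,H}(\FF_1)-\frac{2E_4E_6}{\eta^{24}}\cdot\frac{E_2E_4-E_6}{12\,\eta^{12}} .$$
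The last term, with its sign, is $q^{-3/2}(-120\,q+25200\,q^2+\dots)$. Mirror symmetry gives the invariants $3,\,-1080,\,143370$ over $\PP^2$ and $3,\,-960,\,118170$ over $\FF_1$ (see \cite{KMW}), in agreement with this formula.
\end{remark}

\section{Conclusion}

We have proved quasi-modularity and the holomorphic anomaly equation, to all genus, for the smooth Weierstrass Calabi--Yau 3-folds over all weak del Pezzo surfaces. The proof uses no mirror map and no equation of the 3-fold in an ambient toric variety. Its ingredients are one degeneration, a dimension count, and two test geometries.

Along the way we obtained more than the conjecture asks for. Equation \eqref{eqtest1} computes the weights $c_j$, and equation \eqref{eqfinal} then expresses the invariants of all these 3-folds, in all non-zero base classes, through those of the Schoen manifold alone.

Three questions remain open. The first is the elliptic transformation law in $u$ for non-reduced classes, which is what separates theorem \ref{thmain} from the full conjecture of \cite{HKK}. The second is the case of singular Weierstrass models, where one expects additional elliptic variables. The third is the cycle-valued form of the conjecture proposed in \cite{OP2}.

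\appendix

\section{Invariants of elliptic curves and rational elliptic surfaces}\label{appOP}

The orthogonal complement of the section and of the fibre in $H^2(R,\ZZ)$ is the lattice $E_8(-1)$. We denote by $z$ a point of its complexification, and by $E$ a smooth fibre of $R$.

\begin{theorem}[Oberdieck--Pixton]\label{thOP}
Fix a genus $g$, a number $n$ of marked points, and cohomology classes to be inserted at these points.

{\rm(i)} {\rm\cite{OP1}} For $2g-2+n>0$, the generating series over the degree of the Gromov--Witten classes of an elliptic curve belongs to $H^*(\Mbar_{g,n})\otimes\QQ[E_2,E_4,E_6]$.

{\rm(ii)} {\rm\cite{OP2}} Fix a degree $k$ over $\PP^1$, with $k>0$ or $2g-2+n>0$, and a tautological class on $\Mbar_{g,n}(\PP^1,k)$. Let $N_\alpha$ be the corresponding invariant of $R$, in a class $\alpha$ of degree $k$ over $\PP^1$. Then
$$\eta^{12k}\sum_\alpha N_\alpha\,q^{W\cdot\alpha}\,e^{2\pi i\,z\cdot\alpha}$$
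is a quasi-Jacobi form for the lattice $E_8$. In particular it is holomorphic for all $z$ and all $\tau$ in the upper half plane.

{\rm(iii)} {\rm\cite{OP2}} The same holds for the invariants of $R$ relative to $E$, with given contact orders and given classes at the contact points.
\end{theorem}

We only use the convergence of these series. Differentiating in $\tau$ and $z$, we see that
\begin{equation}\label{eqpoly}
\sum_\alpha\mathcal P(\alpha)\,N_\alpha\,q^{W\cdot\alpha}\quad\text{converges for }0<|q|<1,
\end{equation}
for every polynomial $\mathcal P$ on $H_2(R,\ZZ)$.

The tautological classes include the Chern classes of the Hodge bundle and, by Grothendieck--Riemann--Roch, those of the index bundles of the line bundles $\cO_{\PP^1}(m)$.

One may also insert the cotangent line classes of $\Mbar_{g,n}(R,\alpha)$ itself. They differ from the classes pulled back from $\Mbar_{g,n}(\PP^1,k)$ by loci where a rational tail has a non-zero multiple of the fibre as its class. Unmarked rational curves in such a class have virtual dimension $-1$, so these loci do not contribute. For the same reason, the invariants with $g=k=0$ and $\alpha\neq0$ vanish for every $n$.

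\section{Proof of Lemma \ref{lemtest}}\label{appproof}

{\bf Lemma \ref{lemtest}}
{\em With the notations of section \ref{secpoles}, for all $\ell\geq1$ and $0\leq j\leq\ell$, the series $Z_{\ell f}(B,L)$ and $Z_{\ell f-je}(B',L')$ are convergent.}

\medskip
Each coefficient of these series is a polynomial in the connected series $F_{g,\beta}$, with $\beta\cdot f=0$. So it suffices to prove that these $F_{g,\beta}$ converge for $0<|q|<1$.

\subsection{The 3-fold $Y'$}

The two pencils $L'$ and $f$ define a map $B'\to\PP^1\times\PP^1$, which contracts $e'$. The Weierstrass coefficients are pulled back from the first factor. Hence $Y'$ is the blow-up of $R\times\PP^1$ along $E\times\{0\}$, with exceptional divisor $E\times e'$.

The torus $\CC^*$ acts on the second factor, and preserves $\sigma(e_0)$. Its fixed locus in $Y'$ has three components:

- the surface $R_\infty=R\times\{\infty\}$, whose normal bundle is trivial;

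- the proper transform $R_0$ of $R\times\{0\}$, whose normal bundle is $\pi^*\cO(-1)$;

- the curve $E_0=E\times(e'\cap e_0)$, whose normal bundle is trivial.

\smallskip
A class with $\beta\cdot f=0$ has degree zero over the second factor. So a connected fixed stable map either lies in $R_\infty$, or is described by a graph. The vertices of the graph are stable maps to $R_0$ or to $E_0$, and its edges are covers of curves $\{x\}\times e'$, with $x\in E$.

Fix $g$ and $\beta$. The number of edges and their degrees are bounded in terms of $\beta$. So there are finitely many graphs, once we forget the curve classes of the vertices and remember only their base classes.

We apply the virtual localization formula \cite{GP}, and write the incidence conditions between edges and vertices with the K\"unneth decomposition of the diagonal. The contribution of a graph becomes a finite sum of products of vertex integrals, whose coefficients do not depend on the curve classes of the vertices. Each vertex integral is an invariant of $R$ or of $E$. Its integrand is made of evaluation classes, cotangent line classes, and Chern classes of the Hodge bundle or of the index bundle of $\cO_{\PP^1}(-1)$.

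The edges have $W$-degree zero. So the sum over all curve classes factorizes into one $q$-series for each vertex. Each of them converges by appendix \ref{appOP}, or is a constant. This proves the lemma for $Y'$.

\subsection{The 3-fold $Y$}

{\bf Reduction to relative invariants.}
Let $\mathcal E=E\times e_0$. We degenerate $Y$ to the normal cone of $\mathcal E$. The new component is $E\times\FF_1$, and the cycle $\sigma(e_0)$ specializes into it, away from the double locus.

By the degeneration formula, $F_{g,\ell f}$ is a finite sum of products of two kinds of $q$-series:

- connected invariants of $E\times\FF_1$ relative to $E\times\PP^1$. By the product formula \cite{LQ}, they are integrals of Gromov--Witten classes of $E$ against classes which do not depend on $q$. They converge by theorem \ref{thOP}(i). In the unstable range the genus is zero, and the series is a constant.

- connected invariants of $(Y,\mathcal E)$, with no interior marked point, whose base class is a positive multiple of $f$.

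\smallskip
It remains to treat the second kind. We adapt the argument used in \cite{Ko,BG} for pencils of quadrics: the points where a curve meets the common elliptic curve are constrained by Abel's theorem.

Fix a genus $g$, a base class $\ell f$, and contact orders $\mu_1,\dots,\mu_s$ with $\sum\mu_i=\ell$. Let $M_\nu$ be the space of connected relative stable maps of degree $\nu$. Its virtual dimension is $s$. Every such map lies over one surface $R_t$ of the family $Y\to\PP^1$. Recording the contact points and $t$ gives
$$\ev:M_\nu\to E^s\times\PP^1 .$$
We have to show that for every $\gamma\in H^*(E^s\times\PP^1)$, the series
\begin{equation}\label{eqseries}
\sum_\nu q^\nu\int_{[M_\nu]^\vir}\ev^*\gamma
\end{equation}
converges.

\medskip
{\bf Abel's theorem.}
We take general Weierstrass coefficients. Then every $R_t$ is smooth along $E$ and has at worst rational double points. Its minimal resolution is a rational elliptic surface, whose Picard group is countable. Define
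$$\Sigma:E^s\to\Pic^\ell(E),\qquad \Sigma(x)=\cO_E\Big(\sum_i\mu_ix_i\Big).$$

Consider a relative map over $t$, with contact points $x$, and let $D\subset R_t$ be its image cycle. Then
\begin{equation}\label{eqabel}
\Sigma(x)=\cO(D)|_E .
\end{equation}
Indeed, over $t$ each expanded level of the target is $E\times\PP^1$, and a curve in $E\times\PP^1$ cuts linearly equivalent divisors on the two ends. The components which project onto $E$ do not matter, because $\cO(E)|_E$ is trivial.

So over each $t$, the image of $\ev$ lies in a countable union of fibres of $\Sigma$, and has dimension at most $s-1$. It follows that $\ev_*[M_\nu]^\vir$ is a combination of $s$-dimensional components of the image, each of which dominates $\PP^1$. Such a cycle is determined by its restriction to a general $t$.

\medskip
{\bf Removing the monodromy.}
The monodromy of $\Pic(R_t)$ fixes the section and the fibre, whose orthogonal complement is definite. So it is finite. Let $\Gamma\to\PP^1$ be a finite cover by a smooth projective curve, of degree $d_\Gamma$, on which it becomes trivial.

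Each class $\alpha\in\Pic(R)$ then defines a morphism
$$\phi_\alpha:\Gamma\to\Pic(E),\qquad t\mapsto\alpha|_E ,$$
and $\phi_{\alpha+\alpha'}=\phi_\alpha+\phi_{\alpha'}$. For $\alpha$ of degree $\ell$ over the base of $R$, let
$$\mathcal Z_\alpha=\{(x,t)\in E^s\times\Gamma\ :\ \Sigma(x)=\phi_\alpha(t)\}.$$

Over the generic point of $\Gamma$, the moduli space splits according to the class $\alpha$. By \eqref{eqabel}, the pull-back of $\ev_*[M_\nu]^\vir$ to $E^s\times\Gamma$ is thus a finite sum $\sum_{W\cdot\alpha=\nu}\zeta_\alpha$, where $\zeta_\alpha$ is a combination of components of $\mathcal Z_\alpha$.

The translations of $E^s$ which preserve $\Sigma$ act transitively on each fibre of $\mathcal Z_\alpha\to\Gamma$, and hence on the components of $\mathcal Z_\alpha$. They act trivially on homology. So all the components are homologous, and
$$[\zeta_\alpha]=N_\alpha\,[\mathcal Z_\alpha]\quad\text{in }H_*(E^s\times\Gamma,\QQ)$$
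for some rational number $N_\alpha$.

We compute $N_\alpha$ by restricting to a general $t$. The normal bundle of $R_t$ in $Y$ is trivial. So the virtual class restricts to that of the relative maps to $(R_t,E)$, capped with the Euler class $(-1)^g\lambda_g$ of the dual Hodge bundle. On a fibre of $\Sigma$, fixing $x_1,\dots,x_{s-1}$ leaves $\mu_s^2$ points. Hence
$$N_\alpha=\frac1{\mu_s^2}\int_{[\Mbar_g(R/E,\alpha,\mu)]^\vir}(-1)^g\lambda_g\prod_{i=1}^{s-1}\ev_i^*[{\rm pt}] .$$
This is an invariant of the type considered in theorem \ref{thOP}(iii).

\medskip
{\bf Summation.}
The class $[\mathcal Z_\alpha]$ is the pull-back of the diagonal of $\Pic^\ell(E)$ by $(\Sigma,\phi_\alpha)$. The map $\phi_\alpha^*$ depends linearly on $\alpha$ on $H^1$, and hence quadratically on $H^2$. So
$$\mathcal P(\alpha)=\frac1{d_\Gamma}\int_{\mathcal Z_\alpha}\gamma$$
is a polynomial in $\alpha$, of degree at most $2$. The series \eqref{eqseries} equals $\sum_\alpha\mathcal P(\alpha)N_\alpha\,q^{W\cdot\alpha}$, which converges by \eqref{eqpoly}. This proves the lemma. \hfill$\square$

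\end{document}
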